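\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\renewcommand{\P}{\mathbb P}
\newcommand{\Ss}{\mathbb S^1}
\newcommand{\G}{\mathsf\Gamma}
\newcommand{\LL}{\mathsf L}
\newcommand{\g}{\gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\bord}{\partial}
\newcommand{\sroot}{\mathsf a}
\DeclareMathOperator{\PGL}{\mathsf{PGL}}
\DeclareMathOperator{\PSL}{\mathsf{PSL}}
\DeclareMathOperator{\PO}{\mathsf{PO}}
\DeclareMathOperator{\diam}{diam}
\setlist[enumerate,1]{label={\upshape(\roman*)}}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem*{prop*}{Proposition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
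\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\title{Quasisymmetric rigidity for non-conformal limit sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, up to quasisymmetry, the limit curves of Zariski dense projective Anosov
representations of surface groups in $\PGL_d(\R)$, for every $d$. Either the curve is Lipschitz,
or the quasisymmetry class of any of its arcs determines $d$, the curve up to a projective
transformation, and the group up to commensurability. For arbitrary one-ended groups we prove the
corresponding Mostow theorem: unless the limit sets are Lipschitz circles, a quasisymmetric
conjugacy is projective.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The limit set of a quasi-Fuchsian closed surface group in $\PSL_2(\C)$ is a Jordan curve, and a
theorem of Bowen \cite{Bowen} says that it is almost always a fractal.

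\begin{thm*}[Bowen]
The limit set of a quasi-Fuchsian closed surface group is a round circle, or has Hausdorff
dimension greater than $1$.
\end{thm*}

Nevertheless, all these curves are quasicircles. Recall that an injective map $f$ between metric
spaces is \emph{quasisymmetric} if there is a homeomorphism $\eta$ of $[0,\infty)$ such that, for
all triples of distinct points,
$$\frac{d(fx,fy)}{d(fx,fw)}\leq\eta\Big(\frac{d(x,y)}{d(x,w)}\Big).$$
Any two quasi-Fuchsian representations of a surface group are conjugate on their limit sets by
such a map. This is the starting point of the Ahlfors--Bers theory, and it means that the
quasisymmetry class of the curve retains nothing about the group. The reason is that the action is
conformal.

Anosov representations \cite{Labourie,GW} do not act conformally, and their limit sets resemble
self-affine sets. Pozzetti--Sambarino--Wienhard \cite{PSW} found an open class, the
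$(1,1,2)$-hyperconvex representations, for which the action on the limit set is still
asymptotically conformal, and they computed the Hausdorff dimension in that class. Much is now
known about dimension without conformality. It equals the affinity exponent for irreducible Anosov
subgroups of $\PGL_3(\R)$, by Li--Pan--Xu \cite{LPX}, and Li--Pan--Zhang \cite{LPZ} proved the
analogous formula in all dimensions for separated self-affine sets with Zariski dense linear
parts. Dimension is a single number, however, and it cannot tell apart the members of a deformation
space.

\subsection{This paper}
We ask what becomes of quasiconformal flexibility when conformality is lost. The answer is that
it gives way to rigidity of the strongest kind.

Let $\G$ be a word-hyperbolic group and let $\rho:\G\to\PGL_d(\R)$ be projective Anosov (see
\S\,\ref{s.anosov}). Its limit set $\LL_\rho\subset\P(\R^d)$ is homeomorphic to $\bord\G$, and we
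give it the restriction of a Riemannian distance on $\P(\R^d)$. We call $\rho$ \emph{Zariski dense}
if its image is Zariski dense in $\PGL_d$. A \emph{Lipschitz circle} is a Jordan curve that is
locally, in smooth charts, the graph of a Lipschitz map of one variable. All Lipschitz circles are
bi-Lipschitz equivalent. Our first observation is that there are no other quasicircles.

\begin{prop*}[Proposition \ref{dichotomy}]
Let $\rho$ be Zariski dense and projective Anosov, with $\bord\G$ connected. If $\LL_\rho$ is a
quasicircle then it is a Lipschitz circle. When $\rho$ is $\{\sroot_1,\sroot_2\}$-Anosov, this
happens if and only if $\rho$ is $(1,1,2)$-hyperconvex.
\end{prop*}

The main result is that every other limit curve determines its group. No equivariance is assumed,
and the two surfaces may have different genera.

\begin{thmA}\label{thA}
Let $\G,\G'$ be fundamental groups of closed orientable hyperbolic surfaces, and let
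$\rho:\G\to\PGL_d(\R)$ and $\rho':\G'\to\PGL_{d'}(\R)$ be Zariski dense and projective Anosov.
Assume that $\LL_\rho$ is not a Lipschitz circle. Then the following are equivalent:
\begin{enumerate}
\item some arc of $\LL_\rho$ embeds quasisymmetrically in $\LL_{\rho'}$;
\item $d=d'$ and a projective transformation maps $\LL_\rho$ onto $\LL_{\rho'}$;
\item $d=d'$ and $\rho(\G)$, $\rho'(\G')$ have conjugate subgroups of finite index.
\end{enumerate}
\end{thmA}

The theorem already has content in the projective plane. Barbot \cite{Barbot} found open sets of
Anosov representations of surface groups in $\PGL_3(\R)$ outside the Hitchin component. Among the
irreducible ones, the dimension of the limit curve takes every value in an interval around $3/2$
\cite{LPX,YZ}. It is natural to compare them with quasi-Fuchsian groups, but they behave in the
opposite way.

\begin{cor*}[Corollary \ref{barbot}]
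The limit curve of an irreducible, non-Hitchin, Anosov representation of a closed orientable
surface group in $\PGL_3(\R)$ is never a quasicircle. Two such curves are quasisymmetrically
equivalent only if they are projectively equivalent. Each equivalence class comes from countably
many conjugacy classes of representations.
\end{cor*}

Theorem \ref{thA} does not hold for all groups. There are continuous families of Zariski dense
groups whose limit sets are $\mathrm C^1$ spheres of dimension at least two, for example those
dividing strictly convex sets \cite{convexes}, and these spheres are bi-Lipschitz equivalent. For
equivariant maps there is no such exception, and one has an analogue of Mostow's theorem.

\begin{thmA}\label{thB}
Let $\G$ be a non-elementary hyperbolic group with connected boundary, and let
$\rho:\G\to\PGL_d(\R)$ and $\rho':\G\to\PGL_{d'}(\R)$ be Zariski dense and projective Anosov.
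Assume that the equivariant homeomorphism $\LL_\rho\to\LL_{\rho'}$ is quasisymmetric. Then either
both limit sets are Lipschitz circles, or $d=d'$ and $\rho$ is conjugate to $\rho'$.
\end{thmA}

The first alternative does occur (Remark \ref{flexible}). Thus, among Zariski dense
$\{\sroot_1,\sroot_2\}$-Anosov representations of one-ended groups in $\PGL_d(\R)$, only the
$(1,1,2)$-hyperconvex ones of \cite{PSW} can have non-trivial quasisymmetric deformations.

Let us state the limits of these results. Zariski density cannot be dropped, as quasi-Fuchsian
subgroups of $\PO(3,1)$ show. We say nothing about disconnected limit sets. In Theorem \ref{thA}
the projective transformation is a limit of rescalings of the given embedding, and we do not claim
that the embedding itself is projective.

\subsection{Earlier work and ideas of the proof}
Canary--Oh--Zimmer \cite{COZ} proved rigidity for \emph{equivariant bi-Lipschitz} maps between
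limit sets of Zariski dense groups. Their theorem has no exceptional case, whereas for
quasisymmetric maps the outcome depends on the shape of the limit set. For self-affine sets, the
closest result we know is that of K\"aenm\"aki--Ojala--Rossi \cite{KOR}, who used weak tangents to
show that quasisymmetrically equivalent horizontal carpets have the same dimension. Yao
\cite{Yao} proved the analogue of Bowen's theorem in $\PGL_3(\R)$, and pointed to the folding of
the limit set as the obstacle to conformal methods. Farre--Pozzetti--Viaggi \cite{FPV} developed
the flexible side of the picture, an Ahlfors--Bers theory for complex hyperconvex representations.
Non-equivariant quasisymmetric rigidity is known for round Sierpi\'nski carpets of measure zero, by
Bonk--Kleiner--Merenkov \cite{BKM}. There the peripheral circles are singled out by the topology,
while a Jordan curve offers no such structure.

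The proof has three parts. First, if $\LL_\rho$ is not a Lipschitz circle, it contains at small
scales pairs of long pieces that run side by side at a nearly constant, much smaller, distance. We
call them \emph{layers}. Second, a quasisymmetric map stretches all parts of a layer by about the
same factor, which is dictated by the distance to the other layer. This argument is known for maps
that preserve a foliation by parallel lines, see Shanmugalingam--Xie \cite{SX}. Zooming at a point
of differentiability, as in Tukia \cite{Tukia} and Schwartz \cite{Schwartz}, then gives a
homeomorphism that carries one linear projection of $\LL_\rho$ exactly to one of $\LL_{\rho'}$.

Any two hyperconvex curves are related in that way, so a further argument is needed. The third part
is an isolation theorem (Proposition \ref{isolation}): for non-Lipschitz curves, the homeomorphisms
with this property form a discrete set. It rests on the facts that the projections have a dense set
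of local maxima, and that the value of a maximum does not depend on the parametrization.
Discreteness then forces equivariance under a subgroup of finite index.

\subsection*{Outline of the paper}
Section \ref{s.2} collects the results we quote and introduces coordinates adapted to a divergent
sequence in $\G$. Section \ref{s.3} characterizes Lipschitz limit sets. In Section \ref{s.4} we
construct layers. In Section \ref{s.5} we pass from quasisymmetric to bi-Lipschitz maps and prove
Theorem \ref{thB}. Section \ref{s.6} concerns surface groups and contains the proof of Theorem
\ref{thA}.

\section{Preliminaries}\label{s.2}

For positive quantities, $a\asymp b$ means that $a/b$ is bounded away from $0$ and $\infty$. Arcs
are never reduced to a point.

\subsection{Quasisymmetric maps}\label{s.qs}
The inverse of an $\eta$-quasisymmetric map $f$ is quasisymmetric, with a control function that
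depends only on $\eta$. For bounded sets $A\subset B$ with $\diam B>0$ one has
\begin{equation}\label{e.diam}
\frac{\diam f(A)}{\diam f(B)}\leq\eta\Big(\frac{2\diam A}{\diam B}\Big).
\end{equation}
See Heinonen \cite[Chapter 10]{Heinonen}. We also use two classical facts about the circle
$\Ss=\bord\mathbb H^2$, see \cite{Ahlfors}.
\begin{itemize}
\item[(Q1)] Suppose a homeomorphism between two compact arcs of $\Ss$ sends adjacent arcs of equal
length to arcs of uniformly comparable lengths. Then it extends to a quasisymmetric homeomorphism
of $\Ss$. (Identify both arcs with $[0,1]$ by M\"obius maps, and extend by reflections.)
\item[(Q2)] Let $F$ be an orientation preserving quasisymmetric homeomorphism of $\Ss$, and let
$\mathcal Q$ be the closure of $\PSL_2(\R)\,F\,\PSL_2(\R)$ in $\mathrm{Homeo}(\Ss)$. Then the
elements of $\mathcal Q$ that fix three given points form a compact set.
\end{itemize}

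\subsection{Hyperbolic groups and Anosov representations}\label{s.anosov}
Throughout the paper $\G$ is a non-elementary hyperbolic group with connected boundary. It acts
minimally on $\bord\G$. By Bestvina--Mess \cite{BM} and the cut point theorem of Bowditch and
Swarup \cite{Swarup}, $\bord\G$ is locally connected and the complement of any point is connected.
A \emph{region} is the closure of a non-empty connected open subset of $\bord\G$. Every point has a
basis of neighborhoods consisting of regions.

Let $\sigma_1\geq\dots\geq\sigma_d$ denote the singular values of a matrix. A representation
$\rho:\G\to\PGL_d(\R)$ is \emph{$\{\sroot_p\}$-Anosov} if $(\sigma_{p+1}/\sigma_p)(\rho(\g))$
decays exponentially with the word length of $\g$, and \emph{projective Anosov} if this holds for
$p=1$. We use the following facts \cite{GGKW,BPS}, see also \cite[Section 3]{PSW}. An
$\{\sroot_p\}$-Anosov representation has continuous equivariant maps $x\mapsto x^p_\rho$ and
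$x\mapsto x^{d-p}_\rho$ from $\bord\G$ to the Grassmannians, with
$x^p_\rho\oplus z^{d-p}_\rho=\R^d$ for $x\neq z$. If $\g_n\to x$ then, for $k\in\{p,d-p\}$, the
span of the $k$ longest axes of the image of the unit ball under $\rho(\g_n)$ converges to
$x^k_\rho$.

For $\rho$ projective Anosov we write $\xi(x)=x^1_\rho$ and $\LL_\rho=\xi(\bord\G)$. If $\g_n\to x$
and $\g_n^{-1}\to z$, then $\g_n$ converges to the constant $x$ uniformly on compact subsets of
$\bord\G-\{z\}$, and every accumulation point of $\rho(\g_n)/\|\rho(\g_n)\|$ has image $x^1_\rho$
and kernel $z^{d-1}_\rho$.

Following \cite{PSW}, an $\{\sroot_1,\sroot_2\}$-Anosov representation is
\emph{$(1,1,2)$-hyperconvex} if $(x^1_\rho\oplus y^1_\rho)\cap z^{d-2}_\rho=\{0\}$ for all
pairwise distinct $x,y,z$. Equivalently, for every $z$ the stereographic projection
$$\pi_z:\bord\G-\{z\}\to\P(\R^d/z^{d-2}_\rho),\qquad x\mapsto x^1_\rho+z^{d-2}_\rho,$$
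is injective. It takes values in the affine line obtained by removing $z^{d-1}_\rho$.

A \emph{projective function} is a quotient $\ell/m$ of two linearly independent linear forms on
$\R^d$. We regard it both as a function on an affine chart of $\P(\R^d)$ and, through $\xi$, as a
function on the open subset of $\bord\G$ where $m$ does not vanish.

\subsection{Zariski dense subgroups}

\begin{lemma}\label{dense}
Let $\tau$ be a homomorphism from $\G$ onto a Zariski dense subgroup of a connected algebraic group
$H$. If $x\in\bord\G$ and $U\subset\bord\G$ is open and non-empty, then
$\{\tau(\g):\g x\in U\}$ is Zariski dense in $H$. In particular, if $\rho$ is Zariski dense and
projective Anosov, then $\xi(U)$ lies in no hyperplane, and no projective function is constant on
$U$.
\end{lemma}

\begin{proof}
Finitely many translates of $U$ cover $\bord\G$, so finitely many left translates of
$\{\g:\g x\in U\}$ cover $\G$. The first claim follows because $H$ is irreducible. The second
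follows because $\PGL_d(\R)$ is transitive on $\P(\R^d)$.
\end{proof}

An element of $\PGL_d(\R)$ is \emph{loxodromic} if its eigenvalues have pairwise distinct moduli.
An element of a product is loxodromic if each of its components is. Its \emph{Jordan projection}
records the logarithms of the ratios of consecutive moduli, in each factor.

\begin{thm}[Benoist \cite{Benoist}, see also {\cite[Chapter 6]{BQ}}]\label{cone}
A Zariski dense subgroup of $\PGL_d(\R)$, or of $\PGL_d(\R)\times\PGL_{d'}(\R)$, contains
loxodromic elements. The closure of the union of the rays through their Jordan projections has
non-empty interior. In particular these projections satisfy no non-trivial linear relation.
\end{thm}

Since $\PGL_d$ is simple, Goursat's lemma and the description of its automorphisms give the
following.

\begin{lemma}\label{goursat}
Let $\rho$ and $\rho'$ be Zariski dense representations of a group in $\PGL_d(\R)$ and
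$\PGL_{d'}(\R)$. Then either $(\rho,\rho')$ is Zariski dense in the product, or $d=d'$ and $\rho'$
is conjugate to $\rho$ or to the dual representation $\rho^*$. In all cases the Zariski closure of
the image of $(\rho,\rho')$ is connected.
\end{lemma}

\subsection{Adapted coordinates}\label{s.coord}
Let $\rho$ be projective Anosov. We describe the metric on small pieces of $\LL_\rho$.

\begin{defi}
A \emph{sequence of box metrics} on a compact space $X$ is a sequence of metrics
$$D_n(x,y)=\max_{1\leq i\leq d-1}s_{i,n}\,|u_{i,n}(x)-u_{i,n}(y)|,
\qquad 1=s_{1,n}\geq s_{2,n}\geq\dots\geq s_{d-1,n}>0,$$
where the functions $u_{i,n}$ are continuous and converge uniformly to functions $u_i$. It is
\emph{flattening} if $d\geq3$ and $s_{2,n}\to0$. In that case $D_n(x,y)\to|u_1(x)-u_1(y)|$
uniformly.
\end{defi}

\begin{lemma}\label{box}
Let $\g_n^{-1}\to z\in\bord\G$ and put $s_{i,n}=(\sigma_{i+1}/\sigma_2)(\rho(\g_n))$. After
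passing to a subsequence, there are bases $(m_n,\ell_{1,n},\dots,\ell_{d-1,n})$ of $(\R^d)^*$,
converging to a basis $(m,\ell_1,\dots,\ell_{d-1})$ with $\ker m=z^{d-1}_\rho$, with the following
property. On each compact $X\subset\bord\G-\{z\}$, for $n$ large, the box metrics $D_n$ defined by
$u_{i,n}=\ell_{i,n}/m_n$ satisfy
$$d\big(\xi(\g_nx),\xi(\g_ny)\big)\asymp\frac{\sigma_2}{\sigma_1}\big(\rho(\g_n)\big)\,D_n(x,y).$$
\end{lemma}

\begin{proof}
Write $\rho(\g_n)=k_n\,\mathrm{diag}(\sigma_1,\dots,\sigma_d)\,l_n$ with $k_n,l_n$ orthogonal, and
take the rows of $l_n$ as a basis. Then $\ker m_n\to z^{d-1}_\rho$, so by transversality the
$u_{i,n}$ converge uniformly on $X$. In the standard affine chart, the point $k_n^{-1}\xi(\g_nx)$
has coordinates $(\sigma_{i+1}/\sigma_1)u_{i,n}(x)$. These tend to $0$, and near the origin the
distance is comparable to the sup norm.
\end{proof}

For powers of one element there is a more convenient choice. Let $\rho(\g)$ be loxodromic. We
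always replace $\g$ by its square, so that the eigenvalues can be taken positive. Let
$e_0,\dots,e_{d-1}$ be an eigenbasis, ordered by decreasing eigenvalue. Then $\xi(\g^+)=[e_0]$ and
$(\g^-)^{d-1}_\rho=\ker e_0^*$. The \emph{coordinates of $\g$} are the functions
$t_i=e_i^*/e_0^*$, for $1\leq i\leq d-1$. Together they define an injective map $t$ on
$\bord\G-\{\g^-\}$, and
\begin{equation}\label{e.lambda}
t_i\circ\g=\lambda_i\,t_i,\qquad 1>\lambda_1>\dots>\lambda_{d-1}>0.
\end{equation}
Hence, on each compact subset of $\bord\G-\{\g^-\}$ and for $n\geq0$,
\begin{equation}\label{e.power}
d\big(\xi(\g^nx),\xi(\g^ny)\big)\asymp\lambda_1^n\max_i\,(\lambda_i/\lambda_1)^n|t_i(x)-t_i(y)|.
\end{equation}
A projective function $\varphi=\ell/m$ that is defined at $\g^+$ is a smooth function of $t$ near
$0$. Its partial derivative $\partial_1\varphi(0)$ is non-zero if and only if
$(m\wedge\ell)(e_0,e_1)\neq0$. By \eqref{e.lambda},
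\begin{equation}\label{e.tangent}
\lambda_1^{-n}\big(\varphi\circ\g^n-\varphi(\g^+)\big)\longrightarrow\partial_1\varphi(0)\,t_1
\end{equation}
uniformly on compact subsets of $\bord\G-\{\g^-\}$.

\section{Lipschitz limit sets and hyperconvexity}\label{s.3}

\begin{prop}\label{dichotomy}
Let $\rho$ be Zariski dense and projective Anosov. The following are equivalent:
\begin{enumerate}
\item $\LL_\rho$ is a Lipschitz circle;
\item some non-empty open subset of $\LL_\rho$ embeds quasisymmetrically in $\R$;
\item some projective function is injective on some non-empty open subset of $\bord\G$.
\end{enumerate}
If $\rho$ is $\{\sroot_1,\sroot_2\}$-Anosov, these conditions hold if and only if $\rho$ is
$(1,1,2)$-hyperconvex.
\end{prop}

\begin{proof}
Clearly (i) implies (ii). Under (ii) or (iii), some region is homeomorphic to an interval. Then
$\bord\G$ has an open subset homeomorphic to $\R$, and by minimality it is a circle.

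Assume (ii). There are an open arc $I$ and a constant $C$ such that
$d(\xi x,\xi w)\leq C\,d(\xi x,\xi y)$ whenever $w$ lies between $x$ and $y$ in $I$. Conjugating a
loxodromic element, we find one, $\g$, with $\g^+\in I$. Let $[x,y]\subset\bord\G-\{\g^-\}$ be an
arc. Applying the inequality in $\g^n[x,y]$ and using \eqref{e.power} gives
$|t_1(x)-t_1(w)|\leq C'|t_1(x)-t_1(y)|$ for all $w\in[x,y]$. Since $t_1$ is not constant on
$[x,y]$, we get $t_1(x)\neq t_1(y)$. So $t_1$ is injective on $\bord\G-\{\g^-\}$, and (iii) holds.

Assume (iii), so that some $\varphi=\ell/m$ is monotone on an open arc $I$. Fix $x\in\bord\G$ and
write $\xi(x)=[v]$. For $v'\notin\R v$, the equation $(m\wedge\ell)(gv,gv')=0$ defines a proper
subvariety of $\PGL_d$. By Lemma \ref{dense}, the differentials at $\xi(x)$ of the functions
$\varphi\circ\rho(\g)$ with $\g x\in I$ therefore span the cotangent space. Choose $d-1$ of them
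that form a smooth chart, and change signs so that all are increasing along $\bord\G$ near $x$.
Each is then a $1$-Lipschitz function of their sum. This proves (i).

Now let $\rho$ be $\{\sroot_1,\sroot_2\}$-Anosov. In an affine coordinate on its target, $\pi_z$
is a projective function, so hyperconvexity implies (iii). Conversely, assume (ii). We showed that
$t_1$, which represents $\pi_{\g^-}$, is monotone. By equivariance $\pi_z$ is monotone for a dense
set of $z$, and by continuity it is weakly monotone for all $z$. It is constant on no arc, so it is
injective.
\end{proof}

\section{Layers}\label{s.4}

We now study limit sets that are not Lipschitz circles. Note that this forces $d\geq3$.

\begin{defi}
Let $\varphi,\psi$ be continuous real functions on an open set $U\subset\bord\G$. Two regions
$X_1,X_2\subset U$ are \emph{layers} for $(\varphi,\psi)$ if
$$\varphi(X_1)\cap\varphi(X_2)\text{ has non-empty interior}\qquad\text{and}\qquad
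\psi(X_1)\cap\psi(X_2)=\emptyset.$$
The pair $(\varphi,\psi)$ is \emph{layered} if every non-empty open subset of $U$ contains layers.
\end{defi}

\begin{lemma}\label{fibers}
Let $U$ be connected, and assume that $\varphi$ is constant on no non-empty open set. If $U$
contains no layers for $(\varphi,\psi)$, then $\psi$ is constant on each fiber of $\varphi$.
\end{lemma}

\begin{proof}
Fix a value $c$, and let $U^+$ and $U^-$ be the closures in $U$ of $\{\varphi>c\}$ and
$\{\varphi<c\}$. They cover $U$. If $x\in U^+\cap\varphi^{-1}(c)$, the image under $\varphi$ of any
connected neighborhood of $x$ contains an interval $[c,c+\delta]$. If $\psi$ took two values on
$U^+\cap\varphi^{-1}(c)$, small regions around the two points would thus be layers. So $\psi$ is
constant on this set, and likewise on $U^-\cap\varphi^{-1}(c)$. If $U^+$ and $U^-$ are both
non-empty then they meet, necessarily in $\varphi^{-1}(c)$, and the two constants agree.
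\end{proof}

By Proposition \ref{dichotomy}, every projection of $\LL_\rho$ to a line folds. The next result
says that no projection to a plane is the graph of a function.

\begin{prop}\label{layered}
Let $\rho$ be Zariski dense and projective Anosov, and assume that $\LL_\rho$ is not a Lipschitz
circle. If $m,\ell_1,\ell_2$ are linearly independent linear forms, then
$(\varphi,\psi)=(\ell_1/m,\ell_2/m)$ is layered on its domain.
\end{prop}

\begin{proof}
Suppose not. By Lemma \ref{fibers}, there is a non-empty connected open set $U$ on which $\psi$ is
constant along the fibers of $\varphi$. By Lemma \ref{dense}, we can conjugate a loxodromic element
to obtain one, $\g$, with $\g^+\in U$ and
$$(m\wedge\ell_1)(e_0,e_1)\neq0,\qquad(m\wedge\ell_1\wedge\ell_2)(e_0,e_1,e_j)\neq0
\quad\text{for all }j\geq2.$$
In the coordinates of $\g$, this says that $\partial_1\varphi$ and the minors
$\partial_1\varphi\,\partial_j\psi-\partial_j\varphi\,\partial_1\psi$ do not vanish at $0$. We
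compose $\varphi$ with an affine map and subtract a multiple of $\varphi$ from $\psi$, so that
$$\varphi(0)=0,\qquad\partial_1\varphi(0)=1,\qquad\partial_1\psi(0)=0,\qquad
\partial_j\psi(0)\neq0\quad\text{for }j\geq2.$$

On the connected set $\bord\G-\{\g^-\}$ the map $t$ is injective, while $t_1$ is not, by
Proposition \ref{dichotomy}. Let $j\geq2$ be the least index such that $t_j$ is not constant on the
fibers of $t_1$. By Lemma \ref{fibers} there are layers $X_1,X_2\subset\bord\G-\{\g^-\}$ for
$(t_1,t_j)$. Fix $a\in\R$ and $r>0$ such that $[a-3r,a+3r]\subset t_1(X_1)\cap t_1(X_2)$.

Put $\varphi_n=\varphi\circ\g^n$ and $\psi_n=\psi\circ\g^n$, with $n$ so large that
$\g^n(X_1\cup X_2)\subset U$. By \eqref{e.tangent},
\begin{equation}\label{e.osc}
\lambda_1^{-n}\varphi_n\to t_1\text{ uniformly on }X_1\cup X_2,\qquad
\diam\psi_n(X_1)=o(\lambda_1^n).
\end{equation}

Let $n$ be large, and let $x\in X_1$ satisfy $|t_1(x)-a|\leq r$. Since $X_2$ is connected,
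\eqref{e.osc} gives $y\in X_2$ with $\varphi_n(y)=\varphi_n(x)$. By the choice of $U$ we also have
$\psi_n(y)=\psi_n(x)$. Moreover $|t_1(y)-a|\leq2r$, so there is $x'\in X_1$ with
$t_1(x')=t_1(y)$. By the choice of $j$, we have $t_i(x')=t_i(y)$ for all $i<j$. The number
$b=t_j(x')-t_j(y)$ belongs to the compact interval $t_j(X_1)-t_j(X_2)$, which does not contain $0$.
The mean value theorem, applied between $t(\g^ny)$ and $t(\g^nx')$, yields
\begin{equation}\label{e.step}
\psi_n(x')-\psi_n(x)=\lambda_j^n\big(b\,\partial_j\psi(0)+o(1)\big),\qquad
|\varphi_n(x')-\varphi_n(x)|\leq C\lambda_j^n,
\end{equation}
uniformly in all choices.

Start from $x_0\in X_1$ with $t_1(x_0)=a$, and set $x_{k+1}=x_k'$ as long as
$|t_1(x_k)-a|\leq r$. By \eqref{e.step}, the increments of $\psi_n$ all have the same sign and have
size at least $c\lambda_j^n$, with $c>0$ independent of $n$. Since $\psi_n$ is bounded on $X_1$,
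the process stops at some $x_N$ with $|t_1(x_N)-a|>r$. Then \eqref{e.osc} and \eqref{e.step} give
$$\tfrac r2\,\lambda_1^n\leq|\varphi_n(x_N)-\varphi_n(x_0)|\leq CN\lambda_j^n
\leq\tfrac Cc\,|\psi_n(x_N)-\psi_n(x_0)|=o(\lambda_1^n),$$
a contradiction.
\end{proof}

\section{From quasisymmetric to bi-Lipschitz}\label{s.5}

\subsection{Stretching along layers}
The following statement is used in the proofs of both theorems.

\begin{prop}\label{stretch}
Let $X\subset\bord\G$ be compact with non-empty interior. Let $(D_n)$ and $(D'_n)$ be flattening
sequences of box metrics on $X$, with limit functions $u_i$ and $u'_i$. Assume that $(u_1,u_2)$ and
$(u'_1,u'_2)$ are layered on the interior of $X$, and that the identity maps $(X,D_n)\to(X,D'_n)$
are $\eta$-quasisymmetric for a fixed $\eta$. Then $u'_1=h\circ u_1$ on some non-empty open subset
of $\bord\G$ contained in $X$, where $h$ is a bi-Lipschitz map between intervals.
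\end{prop}

\begin{proof}
After changing $\eta$, the hypotheses are symmetric in the two sequences. Note that $u_1$ and
$u_1'$ are constant on no open set. Put $\eps_n=s_{2,n}$ and $\eps'_n=s'_{2,n}$.

\emph{The map $h$.} Suppose that $u_1(x)=u_1(y)$, and choose $w$ with $u_1(w)\neq u_1(x)$. Then
$$D'_n(x,y)\leq\eta\big(D_n(x,y)/D_n(x,w)\big)\,D'_n(x,w)\longrightarrow0,$$
so $u'_1(x)=u'_1(y)$. By symmetry and compactness, $u'_1=h\circ u_1$ for a homeomorphism
$h:u_1(X)\to u'_1(X)$.

\emph{Common layers.} Let $Y_1,Y_2$ be layers for $(u_1,u_2)$. The interior points of $Y_1$ that
$u_1$ maps to the interior of $u_1(Y_2)$ form a non-empty open set. Choose in it layers $Z_1,Z_2$
for $(u'_1,u'_2)$. Then $u_1(Z_1)\cap u_1(Z_2)$ is a non-degenerate subinterval of $u_1(Y_2)$. So
there are arbitrarily small regions $X_2\subset Y_2$ that $u_1$ maps into this subinterval. If
$X_2$ is small enough, $u'_2(X_2)$ misses one of the disjoint compact sets $u'_2(Z_1)$,
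$u'_2(Z_2)$. Let $X_1$ be the corresponding $Z_i$. Then $X_1,X_2$ are layers for both $(u_1,u_2)$
and $(u'_1,u'_2)$.

\emph{The estimate.} Fix a non-degenerate compact interval $T$ in the interior of
$u_1(X_1)\cap u_1(X_2)$. Then $h(T)$ lies in the interior of $u'_1(X_1)\cap u'_1(X_2)$. Let
$x,w\in X_1$ have images in $T$, and let $n$ be large. Since $X_1$ is connected, there is a chain
$x=x_0,\dots,x_N=w$ in $X_1$ along which the values of $u_{1,n}$ are equally spaced, with steps at
most $\eps_n$, and
$$N\leq\eps_n^{-1}|u_{1,n}(x)-u_{1,n}(w)|+1.$$
The values $u_1(x_k)$ are within $o(1)$ of $T$, so the values $u'_{1,n}(x_k)$ are within $o(1)$ of
$h(T)$. Since $X_2$ is connected, there are $y_k\in X_2$ with $u'_{1,n}(y_k)=u'_{1,n}(x_k)$. For a
constant $C$ independent of $n,x,w$, we have
$$D_n(x_k,x_{k+1})\leq C\eps_n,\qquad D_n(x_k,y_k)\geq\eps_n/C,\qquad D'_n(x_k,y_k)\leq C\eps'_n.$$
The middle inequality holds because $u_2(X_1)$ and $u_2(X_2)$ are disjoint. Quasisymmetry now gives
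$D'_n(x_k,x_{k+1})\leq C'\eps'_n$, where $C'=C\eta(C^2)$. Summing over $k$,
\begin{equation}\label{e.lip}
|u'_{1,n}(x)-u'_{1,n}(w)|\leq C'\,\frac{\eps'_n}{\eps_n}\big(|u_{1,n}(x)-u_{1,n}(w)|+\eps_n\big).
\end{equation}
Taking $u_1(x)\neq u_1(w)$ shows that $\eps'_n/\eps_n$ is bounded below. By symmetry it is also
bounded above. Letting $n\to\infty$ in \eqref{e.lip}, we see that $h$ is Lipschitz on $T$, and by
symmetry $h^{-1}$ is Lipschitz on $h(T)$. The required open set consists of the interior points of
$X_1$ that $u_1$ maps to the interior of $T$.
\end{proof}

\subsection{Proof of Theorem \ref{thB}}
By Proposition \ref{dichotomy}, if one limit set is a Lipschitz circle then so is the other. Assume
that neither is. By Theorem \ref{cone} and Lemma \ref{goursat}, some $\g$ is loxodromic for both
representations. Let $t_i$ and $t'_i$ be its coordinates. By \eqref{e.power} and Proposition
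\ref{layered}, the box metrics attached to $\g^n$ satisfy the hypotheses of Proposition
\ref{stretch} on any region avoiding $\g^-$. So the projective functions $\varphi=t_1$ and
$\varphi'=t'_1$ satisfy
\begin{equation}\label{e.bilip}
|\varphi(x)-\varphi(y)|\asymp|\varphi'(x)-\varphi'(y)|
\end{equation}
for $x,y$ in a non-empty open set $U$, both sides vanishing together.

Let $\delta\in\G$ be any element that is loxodromic for both representations, with ratios
$\lambda_i(\delta)$ and $\lambda'_i(\delta)$ as in \eqref{e.lambda}. Apply Lemma \ref{dense} to
$(\rho,\rho')$. After conjugating $\delta$, we may assume that $\delta^+\in U$, and that
$\partial_1\varphi(0)$ and $\partial_1\varphi'(0)$ are non-zero in the coordinates of $\delta$. If
$Y$ is a region avoiding $\delta^-$, then \eqref{e.tangent} and \eqref{e.bilip} give, for large $n$,
$$\lambda_1(\delta)^n\asymp\diam\varphi(\delta^nY)\asymp\diam\varphi'(\delta^nY)
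\asymp\lambda'_1(\delta)^n.$$
Hence $\lambda_1(\delta)=\lambda'_1(\delta)$: the first eigenvalue gaps of $\rho(\delta)$ and
$\rho'(\delta)$ agree.

By Theorem \ref{cone}, $(\rho,\rho')$ is then not Zariski dense in the product. If $\rho'$ were
conjugate to $\rho^*$, the first and last gaps of every loxodromic $\rho(\delta)$ would agree. As
$d\geq3$, this also contradicts Theorem \ref{cone}. By Lemma \ref{goursat}, $\rho'$ is conjugate to
$\rho$.\qed

\section{Fundamental groups of surfaces}\label{s.6}

In this section $\G$ and $\G'$ are torsion-free cocompact lattices in $\PSL_2(\R)$, both boundaries
are identified with $\Ss$, and $|J|$ is the length of an arc $J$. The representations $\rho,\rho'$
are Zariski dense and projective Anosov, with boundary maps $\xi,\xi'$.

In Theorem \ref{thA}, the implications (iii)$\Rightarrow$(ii)$\Rightarrow$(i) are clear. We prove
(i)$\Rightarrow$(iii).

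\subsection{Diameters of arcs}
The map $\xi$ need not be quasisymmetric, but it always respects the relative sizes of arcs.

\begin{lemma}\label{arcs}
Let $J_n\subset K_n$ be compact arcs of $\Ss$. Then $|J_n|/|K_n|\to0$ if and only if
$\diam\xi(J_n)/\diam\xi(K_n)\to0$.
\end{lemma}

\begin{proof}
We may pass to subsequences freely. If $|K_n|$ is bounded below, the claim holds because $\xi$ is a
homeomorphism onto its image. Assume $|K_n|\to0$. Expand $K_n$ to a half circle by a hyperbolic
isometry along the diameter through its midpoint, and approximate this isometry by an element
$\g_n^{-1}$ of the cocompact group $\G$. We may then assume that $\g_n^{-1}\to z$, that
$\g_n^{-1}K_n$ converges to an arc $K$ not containing $z$, and that $\g_n^{-1}J_n$ converges to an
arc or a point $J\subset K$. The maps $\g_n$ have bounded distortion near $K$, so
$|J_n|/|K_n|\to0$ exactly when $J$ is a point.

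Use the box metrics of Lemma \ref{box}. The $D_n$-diameter of $\g_n^{-1}J_n$ tends to $0$ if $J$ is
a point. Otherwise it is bounded away from $0$ and $\infty$, because $u_1$ is not constant on $J$.
The latter also applies to $\g_n^{-1}K_n$, and the lemma follows.
\end{proof}

\begin{remark}\label{flexible}
Suppose there is a bi-Lipschitz homeomorphism $c:\LL_\rho\to\Ss$. By Lemma \ref{arcs}, $c\circ\xi$
sends adjacent arcs of equal length to arcs of comparable lengths, so $\xi$ is quasisymmetric.
Hence any two Zariski dense representations of $\G$ whose limit sets are Lipschitz circles are
quasisymmetrically conjugate. This applies, for example, to Zariski dense Hitchin representations.
\end{remark}

From now on we assume that $\LL_\rho$ is not a Lipschitz circle and that
$f:\xi(I)\to\LL_{\rho'}$ is a quasisymmetric embedding, where $I$ is a compact arc. By Proposition
\ref{dichotomy}, $\LL_{\rho'}$ is not a Lipschitz circle either.

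Let $F=\xi'^{-1}\circ f\circ\xi$ on $I$. Conjugating $\G'$ by a reflection if necessary, we assume
that $F$ preserves orientation. If $J_n\subset K_n\subset I$ and $|FJ_n|/|FK_n|\to0$, then
$|J_n|/|K_n|\to0$. This follows from Lemma \ref{arcs} for $\rho'$, then \eqref{e.diam} for
$f^{-1}$, then Lemma \ref{arcs} for $\rho$. So $F$ satisfies the condition in (Q1), and we extend it
to a quasisymmetric homeomorphism of $\Ss$.

Let $\mathcal Q$ be the set defined in (Q2). Since $\G$ and $\G'$ are cocompact, there is a compact
set $\mathcal K\subset\mathcal Q$ with
\begin{equation}\label{e.K}
\mathcal Q=\G'\mathcal K=\mathcal K\,\G.
\end{equation}
We will use the following observation. Let $g\in\mathcal Q$, $a_n\in\G$ and $a'_n\in\G'$. Suppose
that $a_n\to x$, $a_n^{-1}\to z$ and $a_n'^{-1}ga_n\to g_\infty\in\mathcal Q$. Then $a'_n$
converges to the constant $g(x)$ locally uniformly off $g_\infty(z)$, and hence
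\begin{equation}\label{e.ends}
a'_n\to g(x),\qquad a_n'^{-1}\to g_\infty(z).
\end{equation}

\subsection{Matching two projections}

\begin{defi}
A \emph{matching} is a tuple $(g,z,\varphi,\varphi')$ where $g\in\mathcal Q$, $z\in\Ss$, and
$\varphi=\ell/m$, $\varphi'=\ell'/m'$ are projective functions for $\rho$, $\rho'$ such that
$$\ker m=z^{d-1}_\rho,\qquad\ker m'=g(z)^{d'-1}_{\rho'},\qquad
\varphi=\varphi'\circ g\ \text{ on }\Ss-\{z\}.$$
We denote by $\mathcal M$ the set of $g\in\mathcal Q$ that belong to some matching.
\end{defi}

By equivariance of the boundary maps, $\G'\mathcal M\,\G=\mathcal M$. To show that $\mathcal M$ is
not empty, we first find rescalings of $F$ along which both limit sets flatten.

\begin{lemma}\label{bothflat}
There are $a_k\in\G$ and $a'_k\in\G'$ such that $a_k$ converges to an interior point of $I$, the
maps $a_k'^{-1}Fa_k$ converge in $\mathcal Q$, and
$$\frac{\sigma_3}{\sigma_2}\big(\rho(a_k)\big)\to0,\qquad
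\frac{\sigma_3}{\sigma_2}\big(\rho'(a'_k)\big)\to0.$$
\end{lemma}

\begin{proof}
Choose $\g\in\G$ with $\rho(\g)$ loxodromic and $\g^+$ in the interior of $I$. By \eqref{e.K} there
are $\g'_n\in\G'$ such that, along a subsequence, $\g_n'^{-1}F\g^n\to g\in\mathcal K$. We may also
assume that $\wedge^2\rho'(\g'_n)$, divided by its norm, converges to a linear map $P\neq0$. By
Zariski density there is $\delta\in\G'$ such that $\rho'(\delta)$ is loxodromic and its first two
eigenvectors satisfy $P(e_0\wedge e_1)\neq0$. So there is $c>0$ such that, for $n$ and $k$ large,
$$\|\wedge^2\rho'(\g'_n\delta^k)\|\geq c\,\|\wedge^2\rho'(\g'_n)\|\,\|\wedge^2\rho'(\delta^k)\|.$$
For any invertible matrix $A$ one has
$(\sigma_3/\sigma_2)(A)=\|A\|\,\|\wedge^3A\|/\|\wedge^2A\|^2$. Therefore
$$\frac{\sigma_3}{\sigma_2}\big(\rho'(\g'_n\delta^k)\big)\leq
c^{-2}\,\frac{\sigma_3}{\sigma_2}\big(\rho'(\delta^k)\big),$$
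and the right-hand side tends to $0$ as $k\to\infty$.

By \eqref{e.K}, choose $\delta_k\in\G$ with $\delta^{-k}g\delta_k\in\mathcal K$. For fixed $k$, as
$n\to\infty$,
$$\g^n\delta_k\to\g^+,\qquad\frac{\sigma_3}{\sigma_2}\big(\rho(\g^n\delta_k)\big)\to0,\qquad
(\g'_n\delta^k)^{-1}F\g^n\delta_k\to\delta^{-k}g\delta_k.$$
Take $a_k=\g^{n(k)}\delta_k$ and $a'_k=\g'_{n(k)}\delta^k$ with $n(k)$ growing fast enough, and
pass to a subsequence.
\end{proof}

\begin{prop}\label{existence}
The set $\mathcal M$ is not empty.
\end{prop}

\begin{proof}
Take $a_k,a'_k$ from Lemma \ref{bothflat}, with $g_k=a_k'^{-1}Fa_k\to g$ and $a_k^{-1}\to z_0$. By
\eqref{e.ends}, $a_k'^{-1}\to g(z_0)$. Let $X$ be a compact arc avoiding $z_0$. Lemma \ref{box}
gives box metrics $D_k$ on $X$ attached to $\rho(a_k)$. It also gives box metrics near $g(X)$
attached to $\rho'(a'_k)$, and we let $D'_k$ be their pull-backs to $X$ by $g_k$. Both sequences
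are flattening, and their limit functions are layered by Proposition \ref{layered}.

For large $k$ we have $a_kX\subset I$, and $f(\xi(a_kx))=\xi'(a'_kg_kx)$ for $x\in X$. So the
identity maps $(X,D_k)\to(X,D'_k)$ are uniformly quasisymmetric. By Proposition \ref{stretch},
there are an open arc $U$, projective functions $\varphi=\ell/m$ and $\varphi'=\ell'/m'$, and a
bi-Lipschitz map $h$ such that $\varphi'\circ g=h\circ\varphi$ on $U$.

The map $h$ has a non-zero derivative at almost every point of the interval $\varphi(U)$. Choose
$x\in U$ above such a point. Composing $\varphi$ and $\varphi'$ with affine maps, we may assume
that $\varphi(x)=\varphi'(gx)=0$ and
\begin{equation}\label{e.diff}
\varphi'(gy)=(1+o(1))\,\varphi(y)\qquad\text{as }y\to x.
\end{equation}
Choose $b_n\in\G$ within bounded distance of a geodesic ray ending at $x$, with $b_n\to x$. After
passing to a subsequence, $b_n^{-1}x\to x_\infty$ and $b_n^{-1}\to z\neq x_\infty$. By \eqref{e.K}
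we may also assume that $b_n'^{-1}gb_n\to g_\infty\in\mathcal Q$ for some $b'_n\in\G'$.

We normalize linear forms to have norm one and pass to further subsequences. Since $m$ does not
vanish on $x^1_\rho$, the forms $m\circ\rho(b_n)$ converge to a form $m_\infty$ with kernel
$z^{d-1}_\rho$. The forms $\ell\circ\rho(b_n)$ converge to a form $\ell_\infty$ that vanishes on
$(x_\infty)^1_\rho$, and which is therefore independent of $m_\infty$. Thus there are scalars
$c_n\neq0$ such that
$$c_n^{-1}\,\varphi\circ b_n\longrightarrow\varphi_\infty=\ell_\infty/m_\infty$$
locally uniformly on $\Ss-\{z\}$. By \eqref{e.ends} the same argument applies to $\varphi'$ and
$b'_n$. It gives $c_n'^{-1}\varphi'\circ b'_n\to\varphi'_\infty$, where the denominator of
$\varphi'_\infty$ has kernel $g_\infty(z)^{d'-1}_{\rho'}$. Now \eqref{e.diff} reads
$$c'_n\big(\varphi'_\infty\circ g_\infty+o(1)\big)=c_n\big(\varphi_\infty+o(1)\big)$$
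on compact subsets of $\Ss-\{z\}$. Neither limit function is identically zero, so
$\varphi'_\infty\circ g_\infty$ is a non-zero multiple of $\varphi_\infty$. Hence
$g_\infty\in\mathcal M$.
\end{proof}

\subsection{Matchings are isolated}
A compact arc $J$ in the domain of a function $\varphi$ is a \emph{hump} if $\max_J\varphi$ is
strictly greater than the values of $\varphi$ at both endpoints. For a projective function, every
arc of the domain contains a hump. Indeed, on an arc without humps $\varphi$ is weakly monotone on
each side of a minimum. It is then injective on a subarc by Lemma \ref{dense}, contrary to
Proposition \ref{dichotomy}.

\begin{prop}\label{isolation}
The set $\mathcal M\cap\mathcal K$ is finite.
\end{prop}

\begin{proof}
Let $(g_n,z_n,\varphi_n,\varphi'_n)$ be matchings with $g_n\to g\in\mathcal K$. It suffices to show
that $g_n=g$ along a subsequence.

\emph{The limit is a matching.} We may assume that $z_n\to z$. Write $\varphi_n=\ell_n/m_n$ and
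$\varphi'_n=\ell'_n/m'_n$ with unit forms $m_n\to m$ and $m'_n\to m'$. Fix $x_0\neq z$. Composing
$\varphi_n$ and $\varphi'_n$ with the same affine map, we arrange that $\varphi_n(x_0)=0$ and
$\|\ell_n\|+\|\ell'_n\|=1$. Along a subsequence $\ell_n\to\ell$ and $\ell'_n\to\ell'$, and the
functions $\varphi=\ell/m$, $\varphi'=\ell'/m'$ satisfy $\varphi=\varphi'\circ g$ on $\Ss-\{z\}$.
If one of $\ell,\ell'$ were zero then, by Lemma \ref{dense}, so would be the other. So both are
non-zero. As $\varphi(x_0)=\varphi'(gx_0)=0$, both functions are projective functions.

\emph{The map $g$ matches $\varphi_n$ with $\varphi'_n$.} Let $J$ be a hump of $\varphi$, so that
$gJ$ is a hump of $\varphi'$. For large $n$, the arcs $g_nJ$ and $gJ$ differ only near their
endpoints, where $\varphi'_n$ is smaller than its maximum. Therefore
$$\max_J\varphi_n=\max_{g_nJ}\varphi'_n=\max_{gJ}\varphi'_n=\max_J\,(\varphi'_n\circ g).$$
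Two continuous functions with the same maximum on an arc agree at some point of it. So the bilinear
form $B_n=\ell_n\otimes m'_n-m_n\otimes\ell'_n$ vanishes at $(\xi(x),\xi'(gx))$ for some $x\in J$,
for all $n$ larger than a number depending on $J$.

On the finite-dimensional space of bilinear forms on $\R^d\times\R^{d'}$, consider the seminorm
$$N(B)=\max_{x\in\Ss}\big|B\big(\xi(x),\xi'(gx)\big)\big|,$$
computed on unit vectors. Suppose that $N(B_n)>0$ for infinitely many $n$. Modulo the subspace
$\{N=0\}$, a subsequence of $B_n/N(B_n)$ converges to some $B$ with $N(B)=1$. The continuous
function $x\mapsto|B(\xi(x),\xi'(gx))|$ has a zero in every hump of $\varphi$. Its zeros are thus
dense, which contradicts $N(B)=1$. Hence $N(B_n)=0$ for large $n$. That is,
$\varphi_n=\varphi'_n\circ g$ wherever both sides are defined.

\emph{The maps $g_n$ and $g$ coincide.} Put $k_n=g^{-1}g_n$, which tends to the identity. Since
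also $\varphi_n=\varphi'_n\circ g_n$, we obtain
\begin{equation}\label{e.inv}
\varphi_n\circ k_n=\varphi_n\qquad\text{on }\Ss-\{z_n,k_n^{-1}z_n\}.
\end{equation}
Let $J$ be a hump of $\varphi$. For large $n$, the points at which $\varphi_n|_J$ is maximal lie in
a fixed compact subset of the interior of $J$. By \eqref{e.inv}, $k_n$ and $k_n^{-1}$ preserve this
set of points. As $k_n$ preserves orientation, it fixes the first of them. Using two disjoint
humps, we see that $k_n$ has at least two fixed points for large $n$.

Suppose that $k_n\neq\mathrm{id}$, and let $W$ be a component of the complement of its fixed set.
The two endpoints of $W$ are distinct, so one of them, $p$, differs from $z_n$. Under iteration of
either $k_n$ or $k_n^{-1}$, every point of $W$ converges to $p$. By \eqref{e.inv},
$\varphi_n=\varphi_n(p)$ on $W$ outside the orbit of $z_n$. By continuity $\varphi_n$ is constant
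on an arc, contrary to Lemma \ref{dense}. Hence $g_n=g$.
\end{proof}

\subsection{Proof of Theorem \ref{thA}}
By Proposition \ref{existence} there is a matching $(g,z,\ell/m,\ell'/m')$. By Proposition
\ref{isolation} and \eqref{e.K}, the sets $\G'\backslash\mathcal M$ and $\mathcal M/\G$ are finite.
Considering the stabilizers of the classes of $g$, we find that
$\G_0=\G\cap g^{-1}\G'g$ has finite index in $\G$, and that $g\G_0g^{-1}$ has finite index in
$\G'$.

The representations $\rho_0=\rho|_{\G_0}$ and $\rho'_0:\g\mapsto\rho'(g\g g^{-1})$ of $\G_0$ are
Zariski dense and projective Anosov, with boundary maps $\xi$ and $\xi'\circ g$. The bilinear form
$B=\ell\otimes m'-m\otimes\ell'$ has rank two, and it vanishes on the $\G_0$-invariant set
$$\big\{\big(\xi(x),\xi'(gx)\big):x\in\Ss\big\}\subset\P(\R^d)\times\P(\R^{d'}).$$
So $(\rho_0,\rho'_0)$ is not Zariski dense in the product. By Lemma \ref{goursat}, $d=d'$ and
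$\rho'_0$ is conjugate to $\rho_0$ or to $\rho_0^*$.

In the second case, identify $\R^{d'}$ with $(\R^d)^*$, so that $\xi'(gx)$ is the annihilator of
$x^{d-1}_\rho$. By Zariski density, $B(v,\theta)=0$ whenever $\theta(v)=0$. Writing
$B(v,\theta)=\theta(Av)$, this says that every vector is an eigenvector of $A$. Then $A$ is scalar
and $B$ has rank $0$ or $d$. This is impossible, since $d\geq3$. Hence $\rho'_0$ is conjugate to
$\rho_0$, which proves (iii).\qed

\subsection{Curves in the projective plane}

\begin{cor}\label{barbot}
Let $\rho:\G\to\PGL_3(\R)$ and $\rho':\G'\to\PGL_3(\R)$ be irreducible, Anosov and not Hitchin.
Then $\LL_\rho$ is not a quasicircle, and it is quasisymmetrically equivalent to $\LL_{\rho'}$ only
if it is projectively equivalent to it. For a given $\rho$, this happens for at most countably many
conjugacy classes of $\rho'$.
\end{cor}

\begin{proof}
An irreducible, proximal subgroup of $\PGL_3(\R)$ that is not virtually solvable is either Zariski
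dense or conjugate into $\PO(2,1)$. In the latter case $\rho$ would be Fuchsian, hence Hitchin. So
$\rho$, and likewise $\rho'$, is Zariski dense.

In dimension three, projective Anosov representations are $\{\sroot_1,\sroot_2\}$-Anosov. If $\rho$
were $(1,1,2)$-hyperconvex, no three points of $\LL_\rho$ would be collinear. Then $\LL_\rho$ would
bound an invariant properly convex domain, and $\rho$ would be Hitchin by Choi--Goldman \cite{CG}.
By Proposition \ref{dichotomy}, $\LL_\rho$ is therefore neither a quasicircle nor a Lipschitz
circle, and Theorem \ref{thA} applies.

If the curves are equivalent, then $\rho'$ is conjugate to a representation with values in the
commensurator of $\rho(\G)$. By Zariski density, an element of the commensurator is determined by
the isomorphism it induces between two finite index subgroups of $\rho(\G)$. So the commensurator
is countable, and the last claim follows.
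\end{proof}

\end{document}
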